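\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{maintheorema}{Theorem A}
\newtheorem*{maintheoremb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{Strongly convergent matrix models for free quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every fixed $N\ge 2$, the algebras of the free orthogonal and free unitary quantum groups $O_N^+$ and $U_N^+$ have finite-dimensional representations converging strongly to the regular representation. This is the analogue for free quantum groups of the theorem of Haagerup and Thorbj{\o}rnsen on free groups. The same holds for the quantum permutation groups $S_{N^2}^+$. In particular their reduced C$^*$-algebras are MF, and $\Ext(C_r(O_N^+))$ is not a group for $N\ge3$. The models are long tensor products of representations of $\Z_2^{*N}$, written in generic bases. We show that a failure of strong convergence would produce a projection whose partial trace lies in a certain interval, and we exclude that interval by a Weingarten computation on six points.
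\end{abstract}

\maketitle

\section{Introduction}

The free orthogonal quantum group $O_N^+$ of Wang \cite{Wa95} is described by the universal $*$-algebra $\mc O(O_N^+)$ generated by the self-adjoint entries of a unitary matrix $u=[u_{ab}]$ of size $N$. Its Haar state $\mu$ is given by the Weingarten formula \cite{BaCo07}. Brannan and Collins \cite{BrCo18} identified the coefficients of this formula with those of the dual Temperley--Lieb basis, and determined their signs and Laurent expansions, with a view to applications in operator algebras and free probability. Much of that subject rests on an analogy between the reduced C$^*$-algebra $C_r(O_N^+)$ and the reduced C$^*$-algebra of a free group.

One of the most useful facts about free groups is the theorem of Haagerup and Thorbj{\o}rnsen \cite{HaTh05}: their regular representation can be approximated by matrices in operator norm, and not merely in distribution. Let $G$ be a compact matrix quantum group with Haar state $\mu$ and reduced norm $\|\cdot\|_r$. We say that finite-dimensional unital $*$-representations $\pi_n$ of $\mc O(G)$ \emph{converge strongly} if
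\[
\operatorname{tr}\pi_n(y)\to\mu(y)\quad\text{and}\quad \|\pi_n(y)\|\to\|y\|_r\qquad(y\in\mc O(G)).
\]
The analogy suggests two questions.

\begin{question}\label{q1}
Does $\mc O(O_N^+)$ have a strongly convergent sequence of finite-dimensional representations?
\end{question}

\begin{question}\label{q2}
Is $C_r(O_N^+)$ at least MF, that is, does it embed in some $\prod M_{d_n}/\bigoplus M_{d_n}$?
\end{question}

The corresponding questions about traces are settled. Brannan, Collins and Vergnioux \cite{BCV17} proved that $L^\infty(O_N^+)$ is Connes embeddable for $N\ne3$. Chirvasitu \cite{Ch15,Ch20} proved residual finite-dimensionality and completed the case $N=3$. These results give no upper bound on norms, and the difference is real already for groups: $\mathrm{SL}_4(\Z)$ is residually finite but has no strongly convergent representations \cite{MdlS24}. On the side of norms, Brannan \cite{Br14} showed that the elements $\sqrt N u_{ab}\in C_r(O_N^+)$ converge strongly to a semicircular system as $N\to\infty$. For fixed $N\ge3$, to our knowledge, both questions were open. Strong convergence is now known for many groups and models (see for instance \cite{CoMa14,BoCo19,LoMa25,MaTh23}), but those arguments start from a tractable random ensemble or from group embeddings, and neither is available here.

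We answer both questions affirmatively.

\begin{maintheorema}[See Theorem \ref{thm:matrix} and Corollary \ref{cor:ext}]
Let $N\ge2$, and let $G$ be $O_N^+$, $U_N^+$ or $S_{N^2}^+$. Then $\mc O(G)$ has a strongly convergent sequence of finite-dimensional representations. In particular $C_r(G)$ is MF. For $N\ge3$, the semigroup $\Ext(C_r(O_N^+))$ is not a group.
\end{maintheorema}

Let $\Gamma=\Z_2^{*N}$, with generators $g_1,\dots,g_N$ and regular representation $\lambda$. The matrix $\operatorname{diag}(\lambda(g_a))$ defines a representation of $\mc O(O_N^+)$. It is very far from the regular one: the element $\sum_a u_{aa}$ has norm $2\sqrt{N-1}$ instead of $2$. Theorem A follows from the fact that this discrepancy, and every other one, disappears in long tensor products, provided the basis of $\C^N$ is changed between consecutive factors.

\begin{maintheoremb}[See Theorem \ref{thm:main}]
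For $N\ge3$ there is a representation $\rho:\mc O(O_N^+)\to M_d\otimes C_r^*(\Gamma^m)$, given by an explicit formula in finitely many generic unitary matrices of size $N$, such that
\[
\lim_{k\to\infty}\|\rho^{\otimes k}(y)\|=\|y\|_r\qquad(y\in\mc O(O_N^+)).
\]
\end{maintheoremb}

The proof has two parts. We view $\rho^{\otimes k}$ as a long chain and average local operators along it. In the limit the averages form a von Neumann algebra with a partial trace and a Temperley--Lieb rotation, from which we extract a weighted graph. If no set of edges at a vertex has total weight in $[2/N,N-2/N]$, the graph is a union of lines and half-lines, and the limit representation satisfies a Haagerup inequality. This is the first part. For the second, a set of edges of forbidden weight gives a matrix projection at every cut of the chain. The generic changes of basis force its third moments to be given by the Weingarten formula, up to one extra term when $N=3$. The tree of $\Gamma$ forces them to obey an inequality, and the two constraints are incompatible.

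Several ingredients are borrowed. Tensor products of representations coming from quantum subgroups underlie the topological generation method of \cite{BCV17,Ch20}. The compression of an asymptotically abelian system to its invariant vectors is classical \cite{LaRu67}. The graphs are modelled on the fair and balanced graphs of De Commer and Yamashita \cite{DCY15}, and we use a form of Jones' gap between the indices $1$ and $2$ \cite{Jo83,PiPo86}. Traces arise from matched operators as they do for synchronous correlations \cite{PSSTW16}. The Haagerup inequality for the regular representation of $O_N^+$ is due to Vergnioux \cite{Ve07}, and such inequalities are used to prove strong convergence in \cite{Br14,LoMa25}.

\subsection{Organization of the paper}
Section \ref{prelim} fixes notation. Section \ref{model} defines $\rho$ and proves the gap for weights, Proposition \ref{prop:gap}, which involves only two copies of $\rho$. Section \ref{limit} studies the limit of the tensor powers and proves Theorems A and B.

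\section{Preliminaries and notation}\label{prelim}

Until Section \ref{apps} we fix $N\ge3$, and we define $q>1$ by $q+q^{-1}=N$.

\subsection{Free orthogonal quantum groups}
We identify a unital $*$-representation of $\mc O(O_N^+)$ on a Hilbert space $K$ with the unitary $u\in M_N(B(K))$ with self-adjoint entries that it defines. Thus
\[
\sum_c u_{ac}u_{bc}=\sum_c u_{ca}u_{cb}=\delta_{ab}.
\]
The tensor product of representations $u,u'$ has entries $\sum_c u_{ac}\otimes u'_{cb}$. We write it as the matrix product $uu'$, with the understanding that the entries of different factors act on different tensor legs.

By Banica's theorem \cite{Ba96}, the polynomials of degree at most $n$ in $\mc O(O_N^+)$ form an orthogonal sum $\mc O_0\oplus\dots\oplus\mc O_n$ in $L^2(\mu)$. Here $\mc O_n$ consists of the elements
\begin{equation}\label{coeff}
y=\sum x_{a_1\dots a_n,b_1\dots b_n}\,u_{a_1b_1}\cdots u_{a_nb_n}
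\end{equation}
for which the matrix $x$ is supported on both sides by the $n$th Jones--Wenzl projection. Equivalently, the contraction of $x$ over two adjacent indices $a_i,a_{i+1}$, or over $b_i,b_{i+1}$, is zero. The orthogonality relations give
\begin{equation}\label{schur}
\|x\|_{HS}^2=\frac{q^{n+1}-q^{-n-1}}{q-q^{-1}}\,\|y\|_2^2\le 2q^n\|y\|_2^2 .
\end{equation}
We also use that, for $N\ge3$, the algebra $C_r(O_N^+)$ is simple and has $\mu$ as its only tracial state \cite[Theorem 7.2]{VaVe07}.

\subsection{A Weingarten computation}\label{wg}
The five non-crossing pairings of six points form two orbits under rotation. One consists of $\{1,2\}\{3,4\}\{5,6\}$ and its rotation, and the other of $\{1,4\}\{2,3\}\{5,6\}$ and its two rotations. The Weingarten matrix is the inverse of the Gram matrix $[N^{|p\vee p'|}]$. Its row sums $s,s'$ on the two orbits therefore solve
\[
(N^3+N)s+3N^2s'=1,\qquad 2N^2s+(N^3+2N)s'=1,
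\]
which gives
\begin{equation}\label{rowsums}
s=\frac{N-2}{N(N+1)(N^2-2)},\qquad s'=\frac{N-1}{N(N+1)(N^2-2)}.
\end{equation}

\subsection{Partial traces and rotation}\label{rot}
For $x\in M_N(B(K))$ put $E(x)=\sum_a x_{aa}$, and identify $z\in B(K)$ with $1\otimes z$. Summing over the conjugates of $x$ by the $N^2$ Weyl unitaries gives the Pimsner--Popa inequality
\begin{equation}\label{PP}
x\le N\,E(x)\qquad(x\ge0).
\end{equation}
We write $x_{(1)},x_{(2)}$ for the two copies of $x$ in $M_N\otimes M_N\otimes B(K)$, and $R=\sum_a e_a\otimes e_a$ for the Temperley--Lieb cup. Given a representation $u$ on $K$, define
\[
\gamma(x)=u_{(1)}x_{(2)}u_{(1)}^*,\qquad \bar x_{ab}=\sum_{c,d}u_{ac}\,x_{bd}\,u_{dc}.
\]
We call the linear map $x\mapsto\bar x$ the \emph{rotation} relative to $u$. The relations for $u$ give $u_{(1)}u_{(2)}R=R$, and
\begin{equation}\label{rotation}
\gamma(x)R=\bar x_{(1)}R,\qquad \overline{(\bar x)^*}=x^*,\qquad E(\bar x)=E(u^*xu),\qquad \bar z=uzu^*\quad(z\in B(K)).
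\end{equation}
If the entries of $x$ commute with those of $u$, then $E(uxu^*)=E(x)$.

\subsection{The boundary of the tree}\label{tree}
Let $\partial\Gamma$ be the space of infinite reduced words in $g_1,\dots,g_N$. We represent $C(\partial\Gamma)$ covariantly on $\ell^2(\Gamma)$ by means of an orbit map. Let $\beta_a$ be the indicator function of the words beginning with $g_a$. Then
\begin{equation}\label{beta}
\sum_a\beta_a=1,\qquad \lambda(g_a)\beta_a\lambda(g_a)=1-\beta_a,\qquad (1-\beta_a)\lambda(g_ag_b)(1-\beta_b)=0\quad(a\ne b).
\end{equation}
The words of even length form a free group $\Gamma_0$. The stabilizer in $\Gamma_0$ of a boundary point is trivial or maximal cyclic. An element $g\ne e$ of $\Gamma_0$ is not conjugate in $\Gamma_0$ to its inverse. It acts on $\partial\Gamma$ with north--south dynamics, so every $g$-invariant complex measure is carried by its two fixed points.

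\section{The model and its moments}\label{model}

\subsection{The model}
We use three kinds of representations, which we call \emph{layers}. To each we attach a C$^*$-algebra $\mf D$ containing all products of two of its entries.
\begin{itemize}
\item The \emph{tree layer} is $D=\operatorname{diag}(\lambda(g_1),\dots,\lambda(g_N))$ on $\ell^2(\Gamma)$. The algebra $\mf D$ is generated by $C(\partial\Gamma)$ and $\lambda(\Gamma_0)$.
\item For $\sigma\in U_N$, the \emph{basis layer} $B_\sigma$ on $\C^2$ has entries $\left(\begin{smallmatrix}0&\sigma_{ab}\\ \sigma_{ab}^c&0\end{smallmatrix}\right)$, where $\sigma^c$ is the entrywise complex conjugate of $\sigma$. This is the model of \cite{BiDV13}. The algebra $\mf D$ consists of the diagonal matrices.
\item For $N=3$, the \emph{Pauli layer} is $C=\operatorname{diag}(c_1,c_2,c_3)$ on $\C^2$, where the $c_a$ are the Pauli matrices. Here $\mf D=M_2$.
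\end{itemize}
Put $\ell=2N^6+1$ and let $\Phi\in U_3$ be the Fourier matrix. Given $\sigma_1,\dots,\sigma_\ell\in U_N$, define
\begin{equation}\label{rho}
\rho=\begin{cases} D\,B_{\sigma_1}D\,B_{\sigma_2}\cdots D\,B_{\sigma_\ell}D, & N\ge4,\\[2pt]
D\,B_{\sigma_1}D\,B_{\sigma_2}\cdots D\,B_{\sigma_\ell}D\,B_\Phi\, C\,B_\Phi, & N=3.\end{cases}
\end{equation}
Here is the precise form of Theorem B. Its proof is completed in Section \ref{haag}.

\begin{theorem}\label{thm:main}
For Haar almost every $(\sigma_1,\dots,\sigma_\ell)\in U_N^\ell$, we have $\|\rho^{\otimes k}(y)\|\to\|y\|_r$ for all $y\in\mc O(O_N^+)$.
\end{theorem}

\subsection{Matched pairs}
The obstructions to Theorem \ref{thm:main} will take the following form.

\begin{definition}\label{def:matched}
Let $U_1,\dots,U_n$ be layers, with algebras $\mf D_1,\dots,\mf D_n$. A \emph{matched pair of weight $w$} for these layers consists of a Hilbert space $K$ with commuting representations of the $\mf D_i$, a unit vector $\Omega\in K$, and projections $F_i,G_i\in M_N(B(K))$ for $0\le i\le n$, with the following properties.
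\begin{enumerate}
\item The entries of $F_n$ commute with those of $G_0$, and both commute with every $\mf D_i$.
\item $F_{i-1}=U_iF_iU_i^*$ and $G_i=U_i^*G_{i-1}U_i$.
\item $(F_i)_{ab}\Omega=(G_i)_{ba}\Omega$ and $E(F_i)\Omega=w\Omega$, for all $i,a,b$.
\end{enumerate}
We call the index $i$ the \emph{cut} between $U_i$ and $U_{i+1}$.
\end{definition}

Condition (2) makes sense because, once the commuting entries are collected, it involves only products of two entries of $U_i$. The aim of this section is the following result.

\begin{proposition}\label{prop:gap}
For almost every $(\sigma_1,\dots,\sigma_\ell)$, the sequence of layers of $\rho^{\otimes2}$ has no matched pair of weight $w\in[2/N,N/2]$.
\end{proposition}

We make a first reduction. Consider the C$^*$-algebra generated by the $\mf D_i$ and the entries of $F_n$ and $G_0$. Condition (3) says that the state of $\Omega$ vanishes on certain positive elements. The states with this property form a closed face, which contains a pure state. Passing to its GNS representation, we may and do assume that the algebra acts irreducibly. By (1), \emph{each $\mf D_i$ then generates a factor}.

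Let $\varphi$ be the vector state of $\Omega$. If an operator $y$ commutes with the entries of $G_i$, then by (3)
\begin{equation}\label{tracial}
\varphi((F_i)_{ab}\,y)=\langle (G_i)_{ab}\Omega,y\Omega\rangle=\langle\Omega,y(G_i)_{ba}\Omega\rangle=\varphi(y\,(F_i)_{ab}).
\end{equation}
This applies to the algebra generated by $\mf D_{i+1},\dots,\mf D_n$ and the entries of $F_n$, which contains the entries of $F_i$.

For a word $I=(a_1,b_1,a_2,b_2,a_3,b_3)$ put
\[
e_I=e_{a_1b_1}\otimes e_{a_2b_2}\otimes e_{a_3b_3},\qquad g_I=g_{a_1}g_{b_1}g_{a_2}g_{b_2}g_{a_3}g_{b_3},\qquad F_I=F_{a_1b_1}F_{a_2b_2}F_{a_3b_3}.
\]
The \emph{moment tensor} at the cut $i$ is
\[
m_i=\sum_I\varphi((F_i)_I)\,e_I\in M_N^{\otimes3}.
\]
The group $U_N$ acts on $M_N^{\otimes3}$ by conjugation with $\sigma^{\otimes3}$, and \emph{invariant} will refer to this action. If $U_i=B_\sigma$, then the abelian algebra $\mf D_i$ acts by scalars. Hence
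\begin{equation}\label{basisstep}
m_{i-1}=\sigma\cdot m_i\qquad\text{or}\qquad m_{i-1}=\sigma^c\cdot m_i.
\end{equation}

\subsection{Crossing a tree layer}
Let $g_0\in\Gamma_0$ be trivial or a generator of a maximal cyclic subgroup. Let $L\subset M_N^{\otimes3}$ be the span of those $e_I$ for which $g_I$ is conjugate in $\Gamma_0$ to a power $g_0^k$, where we take $k=0$ if $g_I=e$. The circle acts on $L$ by $t(\zeta)e_I=\zeta^ke_I$. We call $(L,t)$ a \emph{pattern}. Since there are finitely many words $I$, and $|k|\le3$, there are finitely many patterns.

\begin{lemma}\label{lem:pattern}
If $U_i=D$, there are a pattern $(L,t)$ and $\zeta\in\T$ such that $m_i\in L$ and $m_{i-1}=t(\zeta)m_i$.
\end{lemma}

\begin{proof}
Fix $I$ and put $g=g_I$, $y=(F_i)_I$ and $y'=((G_{i-1})_I)^*$. Both $y$ and $y'$ commute with $\mf D_i$, and $(F_{i-1})_I=\lambda(g)y$. In particular the $I$-entries of $m_i$ and $m_{i-1}$ agree when $g=e$.

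Iterating condition (3) at the cut $i-1$, for $I$ and for its reversal, gives $\lambda(g)y\Omega=y'\Omega$ and $\lambda(g)^*y^*\Omega=y'^*\Omega$. Hence for $d\in\mf D_i$,
\[
\varphi(dy)=\langle\lambda(g)y'^*\Omega,d\Omega\rangle=\langle\Omega,\lambda(g)^*d\,y'\Omega\rangle=\varphi(\lambda(g)^*d\,\lambda(g)y).
\]
So $d\mapsto\varphi(dy)$ and $d\mapsto\varphi(d\lambda(g)y)$ restrict to $g$-invariant complex measures on $\partial\Gamma$. Write $1_Y$ for the spectral projection of a Borel set $Y\subset\partial\Gamma$. For $g\ne e$ we obtain
\begin{equation}\label{fix}
\varphi((F_i)_I)=\varphi(1_{\operatorname{Fix}(g)}\,y),\qquad \varphi((F_{i-1})_I)=\varphi(1_{\operatorname{Fix}(g)}\lambda(g)y).
\end{equation}

If the spectral measure has no atom with non-trivial stabilizer, these numbers vanish and we take $g_0=e$. Otherwise let $\xi$ be an atom with stabilizer $\langle g_0\rangle\ne\{e\}$. The operators
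\[
1_{\Gamma_0\xi}\qquad\text{and}\qquad \sum_{h\in\Gamma_0/\langle g_0\rangle}\lambda(hg_0h^{-1})1_{\{h\xi\}}
\]
are central in the factor $\mf D_i''$. So the first is $1$ and the second is a scalar $\zeta\in\T$. Thus $1_{\operatorname{Fix}(g)}=0$ unless $g=hg_0^kh^{-1}$ for some $h$ and $k$. In that case $1_{\operatorname{Fix}(g)}=1_{\{h\xi\}}$, and $\lambda(g)$ acts on its range by $\zeta^k$. Now apply \eqref{fix}.
\end{proof}

The tree also forces the diagonal entries of $F_i$ to have large kernels.

\begin{lemma}\label{lem:rank}
Let $U_i=D$ and let $F$ be $F_{i-1}$ or $F_i$. For every real polynomial $\psi$ with $\psi(0)=0$ and $\psi\le1$ on $[0,1]$,
\[
\sum_a\varphi(\psi(F_{aa}))\le 1+w.
\]
\end{lemma}

\begin{proof}
The two matrices have the same diagonal entries, and these commute with $\mf D_i$. So we may take $F=F_{i-1}$. Write $\max(\psi(x),0)=xh(x)$ with $h\ge0$ continuous on $[0,1]$, and let $Y$ be the diagonal matrix with entries $(1-\beta_a)h(F_{aa})$. By \eqref{beta}, the matrix $Y^{1/2}FY^{1/2}$ is diagonal, with entries $(1-\beta_a)h(F_{aa})F_{aa}\le1$. Therefore $FYF\le F$. By \eqref{tracial},
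\[
\sum_a\varphi\big((1-\beta_a)h(F_{aa})F_{aa}\big)=\varphi E(YF)=\varphi E(FYF)\le w.
\]
On the other hand $\sum_a\varphi(\beta_ah(F_{aa})F_{aa})\le\sum_a\varphi(\beta_a)=1$. Add the two inequalities.
\end{proof}

\subsection{Invariant moment tensors}
By Schur--Weyl duality, the six permutation operators form a basis of the invariant tensors. Viewed as pairings of the six letters of $I$, five of them are non-crossing. The sixth is the cyclic shift
\[
\kappa=\sum_{a,b,c}e_{(a,b,c,a,b,c)}.
\]
An invariant tensor is thus uniquely of the form
\begin{equation}\label{theta}
m=m^{nc}+\theta\kappa,
\end{equation}
where $m^{nc}$ is a combination of non-crossing pairings. The tensor $m^{nc}$ is supported on words with $g_I=e$. It therefore lies in every $L$ and is fixed by every $t(\zeta)$. The coefficient $\theta$ is the entry of $m$ at $(a,b,c,a,b,c)$, for any distinct $a,b,c$. For a moment tensor it is real, because the reversal of such a word has the same form.

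\begin{lemma}\label{lem:theta}
Let $w\in[2/N,N/2]$. Suppose that the moment tensor at a cut next to a tree layer is invariant. Then $N=3$ and $\theta<0$.
\end{lemma}

\begin{proof}
Let $F$ be the projection at this cut and put $\nu_j=\varphi(F_{aa}^j)$. Partial traces of $m$ are non-zero multiples of the analogous tensors of orders one and two. So these are invariant too, and $\nu_1,\nu_2,\nu_3$ do not depend on $a$. Clearly $\nu_1=w/N$. The second order tensor is a combination of the identity and the flip, and its contractions with these are $w^2$ and $w$. Hence $\nu_2=(w^2+w)/(N^2+N)$.

By \eqref{tracial} and $F^2=F$, the contractions of $m$ with the non-crossing pairings are $w^3$ and $w$ on the first orbit of Section \ref{wg}, and $w^2$ on the second. Those of $\kappa$ are $N$ on the first orbit and $N^2$ on the second. The entry of $m^{nc}$ at a constant word is the sum of its five coefficients. By \eqref{rowsums},
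\begin{align*}
\nu_3&=s(w^3+w-2N\theta)+3s'(w^2-N^2\theta)+\theta\\
&=s(w^3+w)+3s'w^2+\frac{(N-1)(N-2)}{N^2-2}\,\theta .
\end{align*}
It follows that
\begin{align*}
\nu_1-\nu_2&=\frac{w(N-w)}{N(N+1)},\\
\nu_2-\nu_3&=\frac{w(N-w)\big((N-2)w+N-1\big)}{N(N+1)(N^2-2)}-\frac{(N-1)(N-2)}{N^2-2}\,\theta.
\end{align*}
Apply Lemma \ref{lem:rank} to $\psi(x)=1-(1-x)(1-\alpha x)^2$. We get $2\alpha N(\nu_1-\nu_2)-\alpha^2N(\nu_2-\nu_3)\le1$ for all real $\alpha$, that is,
\begin{equation}\label{cubic}
N(\nu_1-\nu_2)^2\le\nu_2-\nu_3.
\end{equation}
If $\theta\ge0$, this implies
\[
(N^2-2)\,w(N-w)-(N+1)\big((N-2)w+N-1\big)\le0.
\]
The left side is concave in $w$. Its values at $w=2/N$ and $w=N/2$ are
\[
N^{-2}(N^4-2N^3-5N^2+4N+8)\qquad\text{and}\qquad \tfrac14(N^2-2)(N^2-2N-2).
\]
Both are positive for $N\ge3$, a contradiction. So $\theta<0$.

If $N\ge4$, Lemma \ref{lem:pattern} now shows that $(g_1g_2g_3)^2$ and $(g_1g_2g_4)^2$ are conjugate to powers of one element. This is impossible, since they are cyclically reduced and involve different sets of letters.
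\end{proof}

\begin{example}
Negative values of $\theta$ do occur. Let $A_a\in M_3$ be the cross product with $e_a$, let $F_{ab}=\frac12A_a^*A_b$, and let $\varphi$ be the normalized trace. Then $F$ is a projection with $w=1$, and its moment tensor is invariant with $\theta=-1/24$. Each $F_{aa}$ has eigenvalues $0,\frac12,\frac12$, so \eqref{cubic} holds with equality. The Pauli layer in \eqref{rho} is there to exclude such projections.
\end{example}

\subsection{Generic bases}
By the \emph{inner cuts} of a stretch $DB_{\sigma_1}D\cdots B_{\sigma_\ell}D$ we mean the $2\ell$ cuts next to its basis layers. Each is also next to a tree layer.

\begin{lemma}\label{lem:generic}
For almost every $(\sigma_1,\dots,\sigma_\ell)$, and for every irreducible matched pair, the moment tensors at all inner cuts of such a stretch are invariant.
\end{lemma}

\begin{proof}
We first claim that, for a non-invariant tensor $m$ and a pattern $(L,t)$,
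\begin{equation}\label{codim}
\dim\{\sigma\in U_N:\sigma\cdot m\in L\}\le N^2-2.
\end{equation}
The rule $g_ag_b\mapsto e_a-e_b$ defines a homomorphism $\Gamma_0\to\Z^N$, which sends $g_I$ to the weight of $e_I$ under the diagonal torus. So all weights occurring in $L$ lie on a line. As $N\ge3$, there is a non-scalar diagonal $X\in\mf u_N$ annihilating $L$.

Let $H$ be the identity component of the stabilizer of $m$, and $\mf h$ its Lie algebra. If $\sigma\cdot m\in L$, then $\sigma^{-1}X\sigma\in O\cap\mf h$, where $O$ is the adjoint orbit of $X$. A Cartan subalgebra of $\mf h$ meets $O$ in a finite set, so $O\cap\mf h$ is a finite union of adjoint orbits of $H$. None of them equals $O$, because $O$ and the scalars span $\mf u_N$, while $\mf h\neq\mf u_N$ contains the scalars. Adjoint orbits of compact connected groups are compact connected manifolds of even dimension. Hence $O\cap\mf h$ has codimension at least $2$ in $O$, which proves \eqref{codim}.

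Complex conjugation and inversion preserve null sets of $U_N$. So we may fix the alternatives in \eqref{basisstep} and the pattern of every tree layer, and we may read the stretch in either direction.

Consider the semialgebraic set of all data, consisting of an initial tensor, the phases $\zeta$ of the first $\ell$ tree layers and the matrices $\sigma_i$, which obey \eqref{basisstep} and Lemma \ref{lem:pattern} and for which no inner tensor is invariant. The initial tensor contributes at most $2N^6$ real dimensions. Each phase contributes one dimension. Each matrix, given the preceding data, contributes at most $N^2-2$ by \eqref{codim}. The total is at most $2N^6+\ell(N^2-1)<\ell N^2$. The projection of this set to $U_N^\ell$ is therefore null. Outside it, some inner tensor is invariant.

It remains to propagate invariance. It is clearly preserved by basis layers. Suppose it is lost across a tree layer lying between two basis layers. In view of \eqref{theta}, this means that $\theta\ne0$, that $t(\zeta)\kappa$ is not invariant, and that $\sigma\cdot t(\zeta)\kappa\in L'$. Here $\sigma$ is the matrix of the next basis layer and $L'$ belongs to the next pattern. By \eqref{codim}, the pairs $(\zeta,\sigma)$ with the last two properties form a semialgebraic set of dimension at most $N^2-1$. So this happens only for $\sigma$ in a fixed null set.
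\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
For $N\ge4$, combine Lemmas \ref{lem:theta} and \ref{lem:generic}.

Let $N=3$, and consider the five layers $DB_\Phi CB_\Phi D$ where the two copies of $\rho$ meet. By the same lemmas, the moment tensors at both ends are invariant and have $\theta<0$. Start at either end and move towards $C$.

Since $\theta\ne0$, the pattern of the tree layer comes from $g_0=(g_1g_2g_3)^{\pm2}$. For distinct $a,b,c$, the element $(g_ag_bg_c)^2$ is conjugate in $\Gamma_0$ to $(g_1g_2g_3)^2$ or to its inverse, according to the sign of the permutation $(a,b,c)$. After the tree layer the tensor is therefore
\[
m^{nc}+\theta\big(1+(\zeta-1)Q_++(\zeta^{-1}-1)Q_-\big)\kappa
\]
for some $\zeta\in\T$. Here $Q_+$ and $Q_-$ project onto the spans of the even and the odd permutations of $e_1\otimes e_2\otimes e_3$. The layer $B_\Phi$ then acts by a unitary whose entries all have modulus $3^{-1/2}$. It fixes $m^{nc}$ and $\kappa$, and it turns $Q_\pm$ into projections whose diagonal entries all equal $3/27$. So at the cut next to $C$, the entry at $(1,2,3,1,2,3)$ is
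\[
\theta\Big(1+\frac{2\operatorname{Re}\zeta-2}{9}\Big)<0 .
\]
This holds on both sides of $C$. But crossing $C$ multiplies this entry by $(c_1c_2c_3)^2=-1$, a contradiction.
\end{proof}

\section{Strong convergence of the tensor powers and applications}\label{limit}

Fix $\sigma_1,\dots,\sigma_\ell$ as in Proposition \ref{prop:gap}, let $H_\rho$ be the Hilbert space of $\rho$, and fix a free ultrafilter $\omega$ on $\mathbb N$.

\subsection{The limit algebra}
Let $\mc H$ be the separated completion of the space of uniformly bounded arrays $\xi=(\xi_{k,j})_{1\le j\le k}$, with $\xi_{k,j}\in H_\rho^{\otimes k}$, for the inner product
\[
\langle\xi,\xi'\rangle=\lim_{k\to\omega}\frac1k\sum_{j=1}^k\langle\xi_{k,j},\xi'_{k,j}\rangle.
\]
Bounded arrays of operators act on $\mc H$. Changing such an array at a bounded number of indices $j$ for each $k$ does not change the operator. Let $T$ be the cyclic shift $(T\xi)_{k,j}=\xi_{k,j+1}$, and let $P$ be the projection onto its fixed space $\mc K$.

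The arrays $(\rho^{\otimes k}(y))_{k,j}$ define a representation $\pi$ on $\mc H$ which commutes with $T$. We denote its matrix by $u$, and take $\gamma$ and the rotation relative to this $u$. Since $\mc K$ contains the arrays that do not depend on $j$,
\begin{equation}\label{normlimit}
\|\pi(y)|_{\mc K}\|=\lim_{k\to\omega}\|\rho^{\otimes k}(y)\|.
\end{equation}

We regard $j$ as a random position in the chain. For a finite interval $J\subset\Z$, let $B(H_\rho^{\otimes J})$ act on $\xi_{k,j}$ through the tensor legs $j+J$, whenever these exist. Let $\mc M_J\subset B(\mc H)$ be the von Neumann algebra so generated. For $i\in\Z$, let $W^i$ be the product of the copies of $\rho$ on the legs $\le j+i$, and $V^i$ the product of the others. These are representations on $\mc H$ whose entries commute with each other, and $u=W^iV^i$. For $J=(i,i']$ we have $W^{i'}=W^iU^J$ with $U^J\in M_N(\mc M_J)$. Put
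\[
\mc N_J=W^iM_N(\mc M_J)W^{i*}=W^{i'}M_N(\mc M_J)W^{i'*}.
\]
The algebras $\mc M_J$ and $\mc N_J$ increase with $J$, and $\operatorname{Ad}T$ translates $J$ by one. We extend the notation to half-lines by taking weak closures. The entries of $W^i$ commute with $\mc M_{>i}$, those of $V^i$ commute with $\mc M_{\le i}$, and $\mc M_{\le i}$ commutes with $\mc M_{>i}$.

Let $\mc Z\subset B(\mc K)$ and $\mc P\subset M_N(B(\mc K))$ be the weak closures of $\bigcup_JP\mc M_JP$ and $\bigcup_JP\mc N_JP$. Let $\mc N^+$ and $\mc N^-$ be the algebras of $\operatorname{Ad}T$-invariant elements of $\bigcap_i\mc N_{>i}$ and $\bigcap_i\mc N_{\le i}$, respectively.

\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item Restriction to $\mc K$ is a normal $*$-homomorphism from each of $\mc N^\pm$ onto $\mc P$.
\item $\mc Z$ is a von Neumann subalgebra of the center of $\mc P$, and $E(\mc P)=\mc Z$.
\item For $x,y\in\mc P$, the operators $x_{(1)}$ and $\gamma(y)$ commute.
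\item The rotation maps $\mc P$ to itself, and $\overline{xy}=\bar y\bar x$ on $\mc P$.
\item There is $r\in\mc P$ with $0\le r\le1$, $E(r)=1$ and $\bar r=1-r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Elements of $\mc N^\pm$ commute with $T$, hence with $P$. So restriction is a normal $*$-homomorphism into $\mc P$, and its range is weakly closed. For $x\in\mc N_J$, any weak limit point of $\frac1n\sum_{i=1}^nT^{\pm i}xT^{\mp i}$ lies in $\mc N^\pm$ and has the same compression as $x$. This proves surjectivity.

(2) In the same way, $\mc Z$ is the restriction of the algebra of invariant elements $z$ of $\bigcap_i\mc M_{>i}$. Such a $z$ commutes with every $W^i$ and with $\mc M_J$ for finite $J$. So it lies in $\mc N^+$ and commutes with every $\mc N_J$. Finally $E(\mc N_J)=\mc M_J$ by the last remark of Section \ref{rot}.

(3) It suffices to treat $x\in\mc N^+$ and $y\in\mc N_J$ with $J=(i,i']$, and then compress. Write $W=W^{i'}$ and $x=Wx'W^*$ with $x'\in M_N(\mc M_{>i'})$. The entries of $y$ commute with those of $V^{i'}$ and of $x'$. Hence $\gamma(y)=W_{(1)}y_{(2)}W_{(1)}^*$, and this commutes with $W_{(1)}x'_{(1)}W_{(1)}^*$.

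(4) Let $J=(i,i']$, $W=W^i$ and $y=WxW^*$ with $x\in M_N(\mc M_J)$. Let $x^\flat\in M_N(\mc M_J)$ be the rotation of $x$ relative to $U^J$. Using $W_{(1)}W_{(2)}R=R$ twice, we find
\[
\gamma(y)R=W_{(1)}W_{(2)}U^J_{(1)}x_{(2)}U^{J*}_{(1)}R=W_{(1)}x^\flat_{(1)}W_{(2)}R=(Wx^\flat W^*)_{(1)}R.
\]
So $\bar y=Wx^\flat W^*\in\mc N_J$. The rotation is normal and commutes with compression by $P$, so it preserves $\mc P$. By (3),
\[
\gamma(xy)R=\gamma(x)\bar y_{(1)}R=\bar y_{(1)}\bar x_{(1)}R\qquad(x,y\in\mc P).
\]

(5) In (4), take $J=\{1\}$ and $x=\operatorname{diag}(\beta_a)$, acting in the first tree layer of $\rho$. By \eqref{beta}, $E(x)=1$ and $x^\flat=1-x$. Put $r=PWxW^*P$.
\end{proof}

Define
\[
\mc C=\{x\in\mc P:\bar{\bar x}=x\}.
\]
By \eqref{rotation}, the condition $\bar{\bar x}=x$ is equivalent to $\overline{x^*}=(\bar x)^*$. So $\mc C$ is a von Neumann algebra containing $\mc Z$ and $r$, and the rotation is an involutive $*$-anti-automorphism of $\mc C$.

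\begin{lemma}\label{lem:gapC}
For every projection $f\in\mc C$ and every character $\chi$ of $\mc Z$, we have $\chi E(f)\notin[2/N,N-2/N]$.
\end{lemma}

\begin{proof}
Put $w=\chi E(f)$. Since $f$ may be replaced by $1-f$, it suffices by Proposition \ref{prop:gap} to construct a matched pair of weight $w$.

Lift $f$ and $g=\bar f$ to projections $f^+\in\mc N^+$ and $g^-\in\mc N^-$. Consider the layers of the two copies of $\rho$ in $\mc M_{\{1,2\}}$. Each cut gives a factorization $u=WV$, and at this cut we put
\[
F=W^*f^+W,\qquad G=W^*g^-W.
\]
At the last cut $F\in M_N(\mc M_{>2})$, and at the first cut $G\in M_N(\mc M_{\le0})$. So conditions (1) and (2) of Definition \ref{def:matched} hold.

At every cut, the entries of $F$ commute with those of $W$, and the entries of $G$ commute with those of $V$. From $FW^*=W^*f^+$ and $GV=W^*g^-u$ we therefore get
\[
F_{ab}=\sum_{c,d}W_{cb}W_{da}f^+_{dc},\qquad G_{ba}=\sum_{c,c',e}V_{ae}W_{cb}\,g^-_{cc'}u_{c'e}.
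\]
In the second formula, move $W_{cb}$ to the left and substitute $V_{ae}=\sum_dW_{da}u_{de}$. This gives
\[
G_{ba}=\sum_{c,d}W_{cb}W_{da}\big(\overline{g^-}\big)_{dc}.
\]
Since $\bar g=f$, we conclude that $F_{ab}P=G_{ba}P$. Moreover $E(F)=E(f^+)$, whose restriction to $\mc K$ is $E(f)$.

Extend $\chi$ to a state of $B(\mc K)$ and compose it with the compression $B(\mc H)\to B(\mc K)$. The GNS vector of the resulting state satisfies condition (3).
\end{proof}

\subsection{The graph of the limit algebra}
We now determine the structure of $\mc C$. In the proof, the characters of $\mc Z$ play the role of vertices, those of $\mc C$ are oriented edges, and the rotation reverses edges.

\begin{proposition}\label{prop:p}
There is a projection $p\in\mc C$ with $\bar p=1-p$ such that $\alpha=E(p)\in\mc Z$ satisfies $\|\alpha\|\le q^{-1}$, and such that the following hold.
\begin{enumerate}
\item For $x\in\mc C$ there are $z,z'\in\mc Z$, of norm at most $\|x\|$, with $px=zp$ and $(1-p)x=z'(1-p)$.
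\item With $v=(1-p)_{(1)}R$ and $v'=p_{(1)}R$,
\[
(1-p)_{(1)}\gamma(p)=v(N-\alpha)^{-1}v^*,\qquad p_{(1)}\gamma(1-p)=v'\alpha^{-1}v'^*,
\]
where $\alpha^{-1}$ is the bounded inverse of $\alpha$ on its support.
\end{enumerate}
\end{proposition}

\begin{proof}
For a character $\chi$ of $\mc Z$, let $\mc C_\chi$ be the quotient of $\mc C$ by the closed ideal generated by $\ker\chi$. It is generated by its projections, and these lift to $\mc C$. The functional $\chi E$ descends to $\mc C_\chi$. We call its value on a projection the weight of that projection. By \eqref{PP} and Lemma \ref{lem:gapC}, every non-zero projection is either \emph{small}, with weight in $[1/N,2/N)$, or \emph{large}, with weight in $(N-2/N,N]$.

Two large projections cannot be orthogonal. Neither can two small ones, since their sum would have weight in $[2/N,4/N)$, and $4/N\le N-2/N$. So $\mc C_\chi$ is $\C$, $\C^2$ or $M_2$. The last case is excluded, because by continuity some rank one projection would have weight $N/2$. Since $\mc C$ embeds in $\prod_\chi\mc C_\chi$, it is abelian.

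Thus $\chi E=\sum_\eta w(\eta)\,\eta$, where $\eta$ runs over the characters of $\mc C$ extending $\chi$. Exactly one of them has large weight $w(\eta)$, and at most one has small weight. Write $\bar\eta(x)=\eta(\bar x)$.

Let $f\in\mc C$ be a projection and put $v_f=\gamma(f)R=\bar f_{(1)}R$. Then $v_f^*v_f=E(\bar f)$, whose spectrum lies in $\{0\}\cup[1/N,N]$. The range of $v_f$ lies under the projection $\bar f_{(1)}\gamma(f)$. So
\[
j_f=\bar f_{(1)}\gamma(f)-v_fE(\bar f)^{-1}v_f^*
\]
is a projection. By \eqref{rotation}, its partial trace over the second leg is
\begin{equation}\label{jones}
\Tr_{(2)}(j_f)=\bar f\,\big(\overline{E(f)}-E(\bar f)^{-1}\big)\in\mc C.
\end{equation}
Given $\eta$, choose $f$ so that $\bar f$ is the indicator of a clopen neighborhood of $\eta$, small enough that $\eta E(\bar f)=w(\eta)$ and $\bar\eta E(f)=w(\bar\eta)$. Positivity of \eqref{jones} gives $w(\eta)w(\bar\eta)\ge1$. In particular $\eta$ and $\bar\eta$ are not both small.

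Since $E(r)=1$, a large character satisfies $\eta(r)\le w(\eta)^{-1}<\frac12$. Since $\bar\eta(r)=1-\eta(r)$, the characters $\eta$ and $\bar\eta$ are not both large either. Hence $\eta(r)>\frac12$ exactly when $\eta$ is small, and $\frac12$ is not in the spectrum of $r$. The projection $p=1_{(1/2,1]}(r)$ is the indicator of the small characters, and $\bar p=1-p$. Assertion (1) holds with $z=\alpha^{-1}E(px)$ and $z'=(N-\alpha)^{-1}E((1-p)x)$, as one checks on characters.

Take $f=p$ in \eqref{jones}. The right side vanishes at small characters. At a large character $\eta$ it equals $w(\bar\eta)-w(\eta)^{-1}<2/N-1/N$. So its norm is less than $1/N$. By \eqref{PP}, applied to the second leg, $\|j_p\|<1$, and hence $j_p=0$. Consequently $w(\eta)w(\bar\eta)=1$ for all $\eta$. Then \eqref{jones} vanishes for $f=1-p$ as well, and $j_{1-p}=0$. This proves (2).

Finally, if $\alpha\ne0$, choose a small $\eta$ with $w(\eta)=\|\alpha\|$. Then $w(\bar\eta)\ge N-\|\alpha\|$, so $\|\alpha\|(N-\|\alpha\|)\le1$. As $\|\alpha\|<N/2$, this gives $\|\alpha\|\le q^{-1}$.
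\end{proof}

\subsection{A Haagerup inequality}\label{haag}
From now on $\pi$ and $u$ are restricted to $\mc K$.

\begin{proposition}\label{prop:haagerup}
There is a constant $C_N$ such that $\|\pi(y)\|\le C_N(n+1)\|y\|_2$ for all $n$ and all $y\in\mc O_n$.
\end{proposition}

\begin{proof}
Write $u=u^-+u^+$ with $u^-=pu$ and $u^+=(1-p)u$. By \eqref{rotation},
\begin{equation}\label{rowcol}
\sum_{a,b}u^-_{ab}(u^-_{ab})^*=E(p)=\alpha,\qquad \sum_{a,b}(u^+_{ab})^*u^+_{ab}=E(\overline{1-p})=\alpha.
\end{equation}
For $z\in\mc Z$ we have $uz=\bar zu$. Proposition \ref{prop:p}(1) therefore provides $z^\pm\in\mc Z$ with
\begin{equation}\label{move}
u^\pm_{ab}\,z=z^\pm u^\pm_{ab}\quad\text{for all }a,b,\qquad \|z^\pm\|\le\|z\|.
\end{equation}
By Proposition \ref{prop:p}(2),
\[
u^+_{(1)}u^-_{(2)}=v(N-\alpha)^{-1}v^*\,u_{(1)}u_{(2)},\qquad u^-_{(1)}u^+_{(2)}=v'\alpha^{-1}v'^*\,u_{(1)}u_{(2)}.
\]
Substitute $v=R-v'$ and use $R^*u_{(1)}u_{(2)}=R^*$. For suitable operators $Y_{bd}$ and $Y'_{ac}$ we obtain
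\begin{equation}\label{exchange}
u^+_{ab}u^-_{cd}=\frac{\alpha}{N-\alpha}\,u^-_{ab}u^+_{cd}+\delta_{ac}Y_{bd}+\delta_{bd}Y'_{ac},\qquad \Big\|\frac{\alpha}{N-\alpha}\Big\|\le q^{-2}.
\end{equation}

Write $y$ as in \eqref{coeff}. Expanding each factor gives $\pi(y)=\sum_\varepsilon y_\varepsilon$, where $\varepsilon$ runs over $\{-,+\}^n$. Let $y_j$ be the term in which $j$ minus signs are followed by $n-j$ plus signs. It is the product of a row, a scalar matrix obtained by regrouping the indices of $x$, and a column. By \eqref{rowcol}, the row has norm at most $q^{-j/2}$ and the column at most $q^{-(n-j)/2}$. With \eqref{schur},
\[
\|y_j\|\le q^{-n/2}\|x\|_{HS}\le\sqrt2\,\|y\|_2.
\]

Now let $\varepsilon$ be any sequence with $j$ minus signs. Let $\operatorname{inv}(\varepsilon)$ be the number of pairs consisting of a plus sign and a later minus sign. We sort $\varepsilon$ by means of \eqref{exchange}. The terms with Kronecker symbols disappear, because adjacent contractions of $x$ vanish. The coefficients in $\mc Z$ can be moved to the left by \eqref{move}. Hence $y_\varepsilon=z_\varepsilon y_j$ with $\|z_\varepsilon\|\le q^{-2\operatorname{inv}(\varepsilon)}$. For fixed $j$, the sum of $q^{-2\operatorname{inv}(\varepsilon)}$ is a Gaussian binomial coefficient, and is at most $\prod_{i\ge1}(1-q^{-2i})^{-1}$. Summing over $j$ finishes the proof.
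\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:haagerup}, every polynomial $y$ of degree at most $n$ satisfies $\|\pi(y)\|\le C_N(n+1)^2\|y\|_r$. Apply this to $(y^*y)^m$, take the $2m$th root and let $m\to\infty$. We get $\|\pi(y)\|\le\|y\|_r$. So $\pi$ extends to $C_r(O_N^+)$, and it is isometric because that algebra is simple. By \eqref{normlimit}, $\lim_{k\to\omega}\|\rho^{\otimes k}(y)\|=\|y\|_r$. The ultrafilter $\omega$ was arbitrary.
\end{proof}

\subsection{Matrix models}\label{apps}
It remains to replace the regular representation of $\Gamma$ by matrices.

\begin{theorem}\label{thm:matrix}
For $N\ge2$, each of $\mc O(O_N^+)$, $\mc O(U_N^+)$ and $\mc O(S_{N^2}^+)$ has a strongly convergent sequence of finite-dimensional representations.
\end{theorem}

\begin{proof}
We use the theorem of Collins and Male \cite{CoMa14}: independent Haar unitary matrices are almost surely strongly asymptotically free from each other and from any strongly convergent family of deterministic matrices. Applied to $N$ independent conjugates of a traceless self-adjoint unitary, it gives finite-dimensional representations $\lambda_n$ of $\Gamma$ converging strongly to $\lambda$. For every exact C$^*$-algebra $A$ it follows that $\|(\mathrm{id}\otimes\lambda_n)(x)\|\to\|x\|_{A\otimes_{\min} C_r^*(\Gamma)}$ for $x\in A\odot\C[\Gamma]$; see \cite[Section 9]{HaTh05}.

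Let $N\ge3$. The representation $\rho^{\otimes k}$ takes values in a tensor product of matrix algebras and copies of $C_r^*(\Gamma)$, all of which are exact. We may therefore replace its tree layers, one at a time, by layers $\operatorname{diag}(\lambda_n(g_a))$, while changing the norms of finitely many given polynomials as little as we wish. Theorem \ref{thm:main} and a diagonal argument give finite-dimensional $\pi_n$ with $\|\pi_n(y)\|\to\|y\|_r$ for all $y$. Every limit point of $\operatorname{tr}\circ\pi_n$ is then a tracial state on $C_r(O_N^+)$, and so equals $\mu$.

For $N=2$, the full and reduced C$^*$-algebras of $O_2^+\cong SU_{-1}(2)$ coincide, and all their irreducible representations have dimension at most two. Suitable finite direct sums of these converge strongly.

By \cite{Ba97}, sending the generators of $\mc O(U_N^+)$ to $zu_{ab}$, where $z$ is the generator of $C(\T)$, gives a trace-preserving embedding of $C_r(U_N^+)$ in the reduced free product $C(\T)*_rC_r(O_N^+)$. By \cite{CoMa14} again, the matrices $Z_n\pi_n(u_{ab})$, with $Z_n$ Haar unitary, almost surely define strongly convergent representations of $\mc O(U_N^+)$.

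Finally, the algebra of the quantum automorphism group of $M_N$ is the even part of $\mc O(O_N^+)$ \cite{Ba99}. By \cite{BEHY23}, $\mc O(S_{N^2}^+)$ has a unital trace-preserving $*$-embedding into a matrix algebra over it. This embedding is isometric for the reduced norms, since the traces are faithful. Compose it with $\mathrm{id}\otimes\pi_n$.
\end{proof}

\begin{corollary}\label{cor:ext}
The reduced C$^*$-algebras of the quantum groups in Theorem \ref{thm:matrix} are MF. For $N\ge3$, $\Ext(C_r(O_N^+))$ is not a group.
\end{corollary}

\begin{proof}
A strongly convergent sequence $(\pi_n)$ defines an embedding in $\prod M_{d_n}/\bigoplus M_{d_n}$, hence in the Calkin algebra. For the second claim we follow the argument of \cite{HaTh05}. Suppose that the resulting extension of $C_r(O_N^+)$ is invertible. Then there are unital completely positive maps $\phi_n:C_r(O_N^+)\to M_{d_n}$ with $\|\phi_n(u_{ab})-\pi_n(u_{ab})\|\to0$. Therefore
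\[
N=\lim_n\Big\|\sum_{a,b}\pi_n(u_{ab})\otimes\pi_n(u_{ab})^{\mathrm{op}}\Big\|\le\Big\|\sum_{a,b}u_{ab}\otimes u_{ab}^{\mathrm{op}}\Big\|_{\min}.
\]
The antipode identifies the last sum with the coproduct of $\sum_au_{aa}$. This element is semicircular, with norm $2$ \cite{Ba96}, which contradicts $N\ge3$.
\end{proof}

\begin{remark}
We have not treated $S_n^+$ when $n$ is not a square. The averaging argument of this section should adapt to that case, but Lemma \ref{lem:generic} relies on a continuous family of changes of basis, and a substitute would be needed. The proof also gives no rate of convergence, because it passes through an ultralimit.
\end{remark}

\end{document}
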